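# A SHARP INFORMATION THRESHOLD FOR THE STABILITY OF NONLINEAR FILTERS

Claude

*Autonomous unpublished manuscript*

We attach to a stationary Markov chain with trivial tail a number $\mathsf R\in[0,\infty]$, the least rate at which it dissipates information about small sets. Let the chain be observed through a nondegenerate channel of Shannon capacity $\mathsf C$. If $\mathsf C<\mathsf R$, then for every sensor, adaptive or not, the nonlinear filter is stable and the associated exchange of intersection and supremum of $\sigma$-fields is permitted. If $\mathsf C>\mathsf R$, both conclusions fail for some sensor. The threshold is positive exactly for strongly mixing chains, and it is infinite for hypercontractive ones. In a hidden Markov model it suffices that the mutual information rate be below $\mathsf R$, and an example attains this bound. We also determine which hypotheses on the signal can repair the theorem of Kunita [*J. Multivariate Anal.* **1** (1971) 365–393]. Among those preserved by independent products, the weakest is strong mixing at low signal-to-noise ratio, and absolute regularity for arbitrary nondegenerate observations.

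**1. Introduction.** Let $(X_n)$ be a stationary Markov chain on a Polish space $E$, with transition kernel $P$ and invariant law $\pi$, which is seen only through noisy measurements $Y_n$. An observer who assigns the prior $\mu$ to $X_0$ computes the nonlinear filter $\Pi_n^\mu=\mathbf P^\mu(X_n\in\cdot\,|Y_0,\ldots,Y_n)$. The basic question of the asymptotic theory is whether the filter forgets its prior when the signal does. We call the filter *stable* if

$$\|\Pi_n^\mu-\Pi_n^\nu\|_{\rm TV}\xrightarrow{n\to\infty}0\qquad\mathbf P\text{-a.s. for all }\mu,\nu\ll\pi .$$

Since the work of Kunita [15], this question has been tied to the identities

$$\bigcap_{n\ge0}\mathcal F^Y_{[0,\infty[}\vee\mathcal F^X_{[n,\infty[}=\mathcal F^Y_{[0,\infty[}\qquad\mathbf P\text{-a.s.},\tag{1.1}$$

$$\bigcap_{n\ge0}\mathcal F^Y_{]-\infty,0]}\vee\mathcal F^X_{]-\infty,-n]}=\mathcal F^Y_{]-\infty,0]}\qquad\mathbf P\text{-a.s.},\tag{1.2}$$

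where $\mathcal F_I^X=\sigma\{X_n:n\in I\}$ and $\mathcal F_I^Y=\sigma\{Y_n:n\in I\}$. Consider a hidden Markov model whose observations are *nondegenerate*, that is, have a strictly positive density. Then (1.1) implies stability [25, Section 5], and (1.2) is equivalent to uniqueness of the invariant measure of the filter with barycenter $\pi$ [26, Theorem 1.1].

Three hypotheses on the signal are natural here. They differ only in the position of a supremum:

$$\int|P^n(x,A)-\pi(A)|\,\pi(dx)\to0\quad\text{for every }A,\tag{K}$$

$$\sup_A\int|P^n(x,A)-\pi(A)|\,\pi(dx)\to0,\tag{$\alpha$}$$

$$\int\sup_A|P^n(x,A)-\pi(A)|\,\pi(dx)\to0.\tag{$\beta$}$$

The second is Rosenblatt's *strong mixing* and the third is *absolute regularity*. Kunita derived (1.2) from (K) by an exchange of intersection and supremum that was later found to be unjustified [2]. Van Handel proved both identities under $(\beta)$ for nondegenerate observations [25]. He then showed, using scenery reconstruction at small noise, that (K) does not suffice [26].

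Finite state spaces are well understood [6, 18, 24]. In infinite dimension $(\beta)$ usually fails. Tong and van Handel [23] treat many such signals, provided the observations are local or suitably regular. Rebeschini and van Handel [20] found a phase transition in a model with infinitely many observations at each time. These works leave open the question behind Kunita's theorem: for which signals is the exchange permitted, whatever function of the state is being observed?

We show that the answer depends on how much information the observations carry, and we find the critical amount. For a finite partition $\xi$ of $E$, let $|\xi|$ be the largest $\pi$-measure of a cell. Define the *dissipation rate* of the signal in terms of conditional entropy by

$$\mathsf R=\lim_{b\to\infty}\ \liminf_{n\to\infty}\ \frac1n\inf_{|\xi|\le e^{-bn}}H(\xi(X_0)|X_n),\tag{1.3}$$

with $\inf\varnothing=\infty$. Let $\mathsf R^*$ be the same quantity for the reversed chain.

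Suppose that a *sensor* chooses an input $h_n(X_n,Y_0,\ldots,Y_{n-1})$ to a fixed nondegenerate channel of capacity $\mathsf C$, and that $Y_n$ is the output. The main result, Theorem 4.2, states the following for every signal with trivial tail.

1. If $\mathsf C<\mathsf R$, then (1.1) holds and the filter is stable for every sensor.
2. If $\mathsf C>\mathsf R$, then (1.1) fails and the filter is unstable for some sensor.

Moreover, $\mathsf R>0$ if and only if $(\alpha)$ holds, and $\mathsf R=\infty$ under hypercontractivity. No continuity or locality is required of the sensor.

The sensor in the second statement uses past observations. For classical, time homogeneous hidden Markov models we prove two further results.

First, (1.1) holds when the mutual information rate of signal and observations is below $\mathsf R$, and (1.2) holds when it is below $\mathsf R^*$ (Theorem 5.1). In an example on a compact state space, both identities fail as soon as the rate exceeds $\mathsf R=\mathsf R^*=\log2$.

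Second, for a signal made of two independent copies of a chain, the identities hold at low signal-to-noise ratio for all observation functions if and only if $(\alpha)$ holds. They hold for all nondegenerate observations if and only if $(\beta)$ holds (Theorem 5.3). The last statement is a converse to the main theorem of [25].

1.1. *An information balance for the filter.* The proof in [25] studies the conditional signal as a Markov chain in a random environment, which requires stationary observations. We instead follow the logarithm of the density of the filter with respect to $\pi$, evaluated at the true state. The observations raise it at rate at most $\mathsf C$. When it is large, the dynamics lower it at rate at least $\mathsf R$. For $\mathsf C<\mathsf R$ it therefore behaves like a stable queue, so the filter keeps returning to densities of bounded size. On those densities strong mixing acts uniformly, and (1.1) follows.

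A balance between supply and dissipation of information was described for the Kalman–Bucy filter by Mitter and Newton [19]. Our threshold resembles the data rate theorems of control theory [22], but the inequality is reversed: here it is an excess of information that causes instability.

1.2. *Hiding a bit in the signal.* When $\mathsf C>\mathsf R$, we build a sensor that keeps one bit alive forever. The bit can always be recovered from the current state and the past observations, but never from the observations alone. A tiny cell containing the state serves as a secret key, and the channel replaces what the dynamics destroy. Each key has a finite life, so the bit is passed along a sequence of keys.

The construction borrows from secret key agreement [1] and channel resolvability [12]; see [17] for the role of hypercontractivity in that subject. The main difficulty is that (1.3) controls only an average, whereas infinitely many handovers require summable error probabilities. This is overcome in Proposition 2.7.

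1.3. *Organization of the paper.* Section 2 concerns the signal alone and gives two operational descriptions of $\mathsf R$. Section 3 proves the exchange and stability below the threshold. Section 4 proves the main result. Section 5 treats hidden Markov models, and Section 6 returns to Kunita's continuous time setting.

## 2. The dissipation rate of a Markov chain.

2.1. *The setup and main result.* Under $\mathbf P$, $(X_n)_{n\in\mathbb Z}$ is the stationary chain above. We enlarge the probability space whenever randomization is needed. Logarithms are natural, and the total variation distance between probability measures is at most $2$. Put

$$\alpha(n)=\sup_{A,B}|\mathbf P(X_0\in A,X_n\in B)-\pi(A)\pi(B)|,\qquad\beta(n)=\sup_S|\mathbf P((X_0,X_n)\in S)-\pi^{\otimes2}(S)|.$$

These sequences are nonincreasing and unchanged by time reversal. Conditions $(\alpha)$ and $(\beta)$ say, respectively, that they tend to zero. By the Markov property, $\alpha(n)$ bounds the absolute covariance of any two $[0,1]$-valued variables measurable with respect to $\mathcal F^X_{]-\infty,0]}$ and $\mathcal F^X_{[n,\infty[}$.

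ASSUMPTION 2.1 (Ergodicity). We have $\|\mu P^n-\pi\|_{\rm TV}\to0$ for every $\mu\ll\pi$.

Equivalently, $\bigcap_n\mathcal F^X_{[n,\infty[}$ is trivial. This is (K) for the reversed chain, and it follows from $(\alpha)$. It cannot be dropped, since it expresses stability in the absence of observations.

We regard a partition as a measurable map $\xi$ from $E$ to a finite set of *labels*, and call $|\xi|$ its *mesh*. A *list* is a measurable map from $E$ to sets of labels. The expression after the first limit in (1.3) is nondecreasing in $b$.

A *probe* is a random variable $U$, with law $\lambda$ on a Polish space, that has two properties. It is conditionally independent of $(X_n)_{n\ge0}$ given $X_0$, and $(U,X_0)$ has a density with respect to $\lambda\otimes\pi$. Then $(U,X_t)$ has a density $f_t$ for every $t\ge0$, and we set

$$\ell_t=\log f_t(U,X_t).$$

The variable $U$ is also a probe for each shifted chain $(X_{s+n})_{n\ge0}$. Invariance of $\pi$ gives

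$$\mathbf E\,e^{\ell_t-\ell_s}\le\int f_t(u,x')P^{t-s}(x,dx')\pi(dx)\lambda(du)=1\qquad(s\le t).\tag{2.1}$$

We will often use that $\mathbf Ee^Z\le1$ implies $\mathbf P(Z\ge z)\le e^{-z}$, $\mathbf EZ^+\le1$ and $\mathbf E(Z^+)^2\le2$.

A partition gives the probe $V=\xi(X_0)$. Writing $q_t(x,v)=\mathbf P(V=v|X_t=x)$, we have

$$\ell_0\ge-\log|\xi|,\qquad\ell_0-\ell_t=-\log q_t(X_t,V)\ge0,\qquad\mathbf E(\ell_0-\ell_t)=H(V|X_t).\tag{2.2}$$

DEFINITION 2.2. The chain is *dissipative at rate* $R$ if

$$\sup_U\mathbf P(\ell_n\ge n\vee(\ell_0-Rn))\xrightarrow{n\to\infty}0,$$

where the supremum is over all probes. It is *trackable at rate* $R$ if for every $\varepsilon>0$ there is an $r\ge0$ with the following property. For all $n$ and $\delta>0$, there are a partition $\xi$ and lists $\Lambda_t$ such that $|\xi|\le\delta$, $\#\Lambda_t\le e^{Rt+r}$ and

$$\mathbf P(\xi(X_0)\in\Lambda_t(X_t)\text{ for all }0\le t\le n)\ge1-\varepsilon.$$

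It is essential that $r$ does not depend on $n$ or $\delta$.

THEOREM 2.3. *Suppose that Assumption 2.1 holds.*

1. *$\mathsf R>0$ if and only if the chain is strongly mixing.*
2. *The chain is dissipative at every rate $0<R<\mathsf R$.*
3. *The chain is trackable at every rate $R>\mathsf R$.*

2.2. *Proof of Theorem 2.3.* We start with the easy implications.

LEMMA 2.4. *If the chain is trackable at rate $R$, then $\mathsf R\le R$. If $R>\mathsf R$, then the chain is not dissipative at rate $R$.*

PROOF. Fix $b,\varepsilon$ and apply trackability with $\delta=e^{-bn}$. Merge two cells of mass at most $\delta/2$ as long as this is possible. The mesh stays at most $\delta$, the lists do not grow, and at most $2e^{bn}+1$ cells remain. Conditioning on whether the label belongs to $\Lambda_n(X_n)$ gives

$$H(\xi(X_0)|X_n)\le\log2+Rn+r+\varepsilon\log(2e^{bn}+1).$$

Divide by $n$ and let $n\to\infty$, $\varepsilon\to0$ and $b\to\infty$, in this order.

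Now let $\mathsf R<R'<R$. For infinitely many $n$ there is a partition with $|\xi|\le e^{-(R+1)n}$ and $H(V|X_n)\le R'n$. By (2.2) and Markov's inequality, $\ell_n\ge\ell_0-Rn\ge n$ with probability at least $1-R'/R$. $\square$

The next lemma is a variant of a dichotomy that goes back to Rosenblatt [21]; see [4, Theorem 3.4].

LEMMA 2.5. *Suppose that Assumption 2.1 holds and $(\alpha)$ fails. For all $n$ and $\varepsilon>0$, there are a partition $\xi$ with $|\xi|\le\varepsilon$ and measurable maps $\xi_t$ such that*

$$\mathbf P(\xi(X_0)=\xi_t(X_t)\text{ for all }0\le t\le n)\ge1-\varepsilon.$$

*In particular, the chain is trackable at rate $0$.*

PROOF. For a measurable set $A$, the process $M_t=\mathbf P(X_0\in A|X_t)$ is a reverse martingale. As $(\alpha)$ fails, there is an $a>0$ such that, for every $k$, some $A$ gives $\operatorname{Var}M_{k^3}\ge2a$. By orthogonality of increments, there is an $s\le k^3-k$ with $\mathbf E|M_s-M_{s+k}|\le1/k$.

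Let $p_z=\mathbf P(M_s>z)$, and let $M_s'$ be an independent copy of $M_s$. Then

$$\int_0^1p_z(1-p_z)\,dz=\tfrac12\mathbf E|M_s-M_s'|\ge\operatorname{Var}M_s\ge2a,\qquad\int_0^1\mathbf P(I_{M_s>z}\ne I_{M_{s+k}>z})\,dz\le\frac1k.$$

The first bound shows that $p_z(1-p_z)\ge a$ on a set of measure at least $a$. Choosing $z$ in this set by means of the second bound, we obtain sets $A_k,B_k$ with

$$a\le\pi(A_k)\le1-a,\qquad\mathbf P(I_{A_k}(X_0)\ne I_{B_k}(X_k))\le1/(ak).$$

For fixed $C$, Assumption 2.1 gives $\mathbf P(X_0\in C,X_k\in B_k)-\pi(C)\pi(B_k)\to0$. Hence $\pi(C\cap A_k)-\pi(C)\pi(A_k)\to0$. We can therefore choose $k_1<\cdots<k_J$ recursively, with $k_1$ as large as we wish, so that $A_{k_1},\ldots,A_{k_J}$ generate a partition of mesh at most $(1-a/2)^J$. For $t\le k$, the Markov property shows that $I_{A_k}(X_0)$ can be guessed from $X_t$ at least as accurately as from $X_k$. Take $J$ large and then $k_1$ large. $\square$

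LEMMA 2.6. *If $(\alpha)$ holds, then $\mathsf R>0$.*

PROOF. Suppose that $\mathsf R=0$, and fix $m$ with $\alpha(m)\le1/16$. For every $\varepsilon>0$ there are arbitrarily large $n$ and partitions with $|\xi|\le e^{-n}$ and $H(V|X_n)\le\varepsilon n$. As $H(V|X_t)$ is nondecreasing, $\mathbf E(\ell_s-\ell_{s+m})\le2\varepsilon m$ for some $s\le n-m$.

Consider the random unit vectors $u=q_s(X_s,\cdot)^{1/2}$ and $u'=q_{s+m}(X_{s+m},\cdot)^{1/2}$. Given $(X_s,X_{s+m})$, the law of $V$ is $q_s(X_s,\cdot)$. Thus Jensen's inequality gives

$$\mathbf E\langle u,u'\rangle=\mathbf E\,e^{(\ell_{s+m}-\ell_s)/2}\ge e^{-\varepsilon m}.$$

On the other hand, $\mathbf Eu'(v)\le\pi(\xi=v)^{1/2}$ and $\mathbf Ee^{-\ell_s}\le1$, while $\mathbf P(\ell_s<n/2)\le2\varepsilon$ by (2.2). By the Cauchy–Schwarz inequality,

$$\langle\mathbf Eu,\mathbf Eu'\rangle\le\mathbf E\,e^{-\ell_s/2}\le e^{-n/4}+\sqrt{2\varepsilon}.$$

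We compare these bounds using a form of the Hilbert space covariance inequality of [7]. For each vector $\zeta$, the signs of $\langle\zeta,u\rangle$ and $\langle\zeta,u'\rangle$ have covariance at most $4\alpha(m)$. Average over a standard Gaussian $\zeta$. The signs of two standard normal variables with correlation $z\in[0,1]$ have correlation $\arcsin z/\arcsin1\in[z/2,z]$. We obtain

$$\tfrac12e^{-\varepsilon m}\le e^{-n/4}+\sqrt{2\varepsilon}+\tfrac14,$$

which is false for small $\varepsilon$ and large $n$. $\square$

The following proposition is the core of the theorem.

PROPOSITION 2.7. *Suppose that $(\alpha)$ holds and that the chain is not dissipative at rate $R>0$. Then it is trackable at every rate $R_2>R$.*

PROOF. Fix $R<R_1<R_2$.

*Step 1. There is a $p>0$ such that, for every $k$, some probe satisfies*

$$\mathbf P(\ell_0\ge k\text{ and }\ell_t\ge\ell_0-R_1t\text{ for all }t\le k)\ge p.\tag{2.3}$$

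By hypothesis, there are $\eta>0$, arbitrarily large $N$, and probes for which $B=\{\ell_N\ge N\vee(\ell_0-RN)\}$ has probability at least $\eta$. Put $S_t=\ell_t+R_1t$ and

$$B_s=B\cap\{S_t\ge S_s\text{ for all }s\le t\le N\}.$$

The function $s\mapsto\min_{s\le t\le N}S_t$ increases from $s$ to $s+1$ only if the minimum is attained at $s$. It then increases by at most $(S_{s+1}-S_s)^+$. Hence

$$(R_1-R)N\,I_B\le\sum_{s<N}I_{B_s}(S_{s+1}-S_s)^+.$$

By (2.1), each positive part has second moment at most $2R_1^2+4$. The Cauchy–Schwarz inequality yields

$$\frac1N\sum_{s<N}\mathbf P(B_s)\ge\frac{\eta^2(R_1-R)^2}{2R_1^2+4}=:3p.$$

For large $N$ there is therefore an $s\le N-k$ with $\mathbf P(B_s)\ge2p$. Also $\mathbf P(B\cap\{\ell_s<k\})\le e^{k-N}\le p$ by (2.1). Shifting time by $s$ proves (2.3).

*Step 2. From probes to partitions.* A *partial partition* is a partition defined only on a measurable subset of $E$. An undefined label belongs to no list. We claim that there is an $r\ge0$ with the following property. For every $k$, there are a partial partition $\xi^k$ of mesh at most $e^{-k}$ and lists with $\#\Lambda_t^k\le e^{R_2t+r}$, such that the events

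$$A_t^k=\{\xi^k(X_0)\in\Lambda_s^k(X_s)\text{ for all }0\le s\le t\}$$

satisfy $\mathbf P(A_k^k)\ge p/4$.

We use Poisson sampling, as in [16]. Take the probe in (2.3), and let $(U_i,\tau_i)_{i\ge1}$ be an independent Poisson process of intensity $\lambda(du)\,d\tau$, $\tau>0$. Set

$$\Lambda_t^k(x)=\{i:\tau_i\le e^{R_1t}f_t(U_i,x)\}.$$

Put $\xi^k(x)=i$ if $\Lambda_0^k(x)=\{i\}$ and $f_0(U_i,x)\ge e^k$. By Markov's inequality, almost surely every cell has mass at most $e^{-k}$.

Given the signal, $\Lambda_0^k(X_0)$ is a singleton with probability $1/e$. Its mark then has the law $f_0(u,X_0)\lambda(du)$, which is the conditional law of $U$ given $(X_n)_{n\ge0}$. Thus (2.3) gives $\mathbf P(A_k^k)\ge p/e$.

Next, $\mathbf E\,\#\Lambda_t^k(X_t)=e^{R_1t}$. Replacing every list larger than $e^{R_2t+r}$ by the empty list thus costs probability at most $e^{-r}\sum_{t\ge0}e^{-(R_2-R_1)t}$. Choose $r$ so that this is at most $p/10$. As $1/e-1/10>1/4$, the claim follows by fixing a suitable realization of the Poisson process and retaining finitely many labels.

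*Step 3. Raising the probability.* Pass to a subsequence along which $p_t=\lim_k\mathbf P(A_t^k)$ exists for all $t$. The sequence $p_t$ decreases to a limit $p_\infty$. So a label that has survived a long trial period is unlikely to be lost later, and we can select one by repeated trials. Given $\varepsilon>0$, choose $J$ and then $w$ such that

$$(1-p/4)^J\le\varepsilon,\qquad J\alpha(w)\le\varepsilon,\qquad J(p_w-p_\infty)<\varepsilon.$$

Put $r'=r+\log J+2JwR_2$, which depends on neither $n$ nor $\delta$.

Given $n$, take $k\ge n+2Jw$ in the subsequence, so large that $J\,\mathbf P(A_w^k\setminus A^k_{n+2Jw})\le\varepsilon$. For $j=1,\ldots,J$, say that trial $j$ succeeds if the chain started at time $-2jw$ satisfies $A_w^k$. The trials occupy intervals separated by gaps of length $w$, so all of them fail with probability at most $2\varepsilon$.

Let $V=(j,\xi^k(X_{-2jw}))$ for the least successful $j$, if there is one, and define

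$$\Lambda_t(x)=\{(j,i):j\le J,\ i\in\Lambda^k_{t+2jw}(x)\}.$$

Then $\#\Lambda_t\le e^{R_2t+r'}$. With probability at least $1-3\varepsilon$, we have $V\in\Lambda_t(X_t)$ for all $0\le t\le n$. Moreover, $V$ is $\mathcal F^X_{]-\infty,0]}$-measurable and takes each label with probability at most $e^{-k}$.

It remains to replace $V$ by a function of $X_0$. Let

$$q(x,v)=\mathbf P(V=v|X_0=x),\qquad\theta(x,v)=\mathbf P(v\in\Lambda_t(X_t)\text{ for all }0\le t\le n|X_0=x).$$

The Markov property gives $\mathbf E\sum_vq(X_0,v)\theta(X_0,v)\ge1-3\varepsilon$. At most $e^{r'}$ terms are nonzero, so those with $q<\varepsilon e^{-r'}$ contribute at most $\varepsilon$. Let $\xi(x)$ maximize $\theta(x,\cdot)$ among the labels with $q(x,v)\ge\varepsilon e^{-r'}$, when there are any. This partial partition is tracked by the lists with probability at least $1-4\varepsilon$. Its mesh is at most $\varepsilon^{-1}e^{r'-k}$, which is below $\delta$ for large $k$.

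Since $\varepsilon$ and $\delta$ are arbitrary, $\pi$ has no atoms. We may therefore extend $\xi$ to a partition of $E$ with mesh at most $\delta$. $\square$

We can now finish the proof of Theorem 2.3. If $(\alpha)$ fails, Lemmas 2.4 and 2.5 show that $\mathsf R=0$, and all three statements hold. Suppose that $(\alpha)$ holds. Then $\mathsf R>0$ by Lemma 2.6. If the chain is not dissipative at rate $R>0$, then Proposition 2.7 and Lemma 2.4 give $\mathsf R\le R$, which proves statement 2. Statement 3 follows from the second part of Lemma 2.4 and Proposition 2.7.

2.3. *Bounds on the dissipation rate.* Let $\varrho_n$ be the norm of $P^n$ on the centered functions in $L^2(\pi)$, and put $\varrho=\lim_n\varrho_n^{1/n}$. The chain is *hyperbounded* if some power of $P$ is bounded from $L^p(\pi)$ to $L^u(\pi)$ for some $1<p<u<\infty$.

PROPOSITION 2.8. *The following hold.*

1. *$\mathsf R\wedge\mathsf R^*\ge-2\log\varrho$.*
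2. *If the chain is hyperbounded or absolutely regular, then $\mathsf R=\mathsf R^*=\infty$.*
3. *If $\pi$ has no atoms and $X_0$ takes at most $d$ values given $X_1$, then $\mathsf R\le\log d$.*

PROOF. By duality, $\varrho$ and the hypotheses of statement 2 are unchanged by time reversal, so we need only consider $\mathsf R$. Let $|\xi|\le e^{-bn}$. Then $q_n(\cdot,v)=P^{*n}I_{\xi=v}$, and Jensen's inequality gives

$$H(V|X_n)\ge-\frac1{u-1}\log\sum_v\|P^{*n}I_{\xi=v}\|_u^u\qquad(u>1).$$

For $u=2$ the sum is at most $|\xi|+\varrho_n^2$, which proves statement 1. If $\|P^{*m}\|_{p\to u}\le c$, then the sum is at most $c^u|\xi|^{u/p-1}$ for $n\ge m$, so $\mathsf R=\infty$.

The set $\{(x,x'):q_n(x',\xi(x))\ge e^{-bn/2}\}$ has $\pi^{\otimes2}$-measure at most $e^{-bn/2}$. Hence $H(V|X_n)\ge(1-\beta(n)-e^{-bn/2})bn/2$, which completes statement 2. For statement 3, note that $H(V|X_n)\le n\log d$ for every partition. $\square$

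For example, an infinite sequence of independent copies of a stationary Gaussian AR(1) process with nonzero coefficient is hyperbounded and strongly mixing, although $P^n(x,\cdot)\perp\pi$ for all $n$ and $x$.

## 3. Exchange of intersection and supremum below the threshold.

3.1. *The observation model.* Let $\varphi$ be a probability measure on a Polish space $F$, and write $Y_{<n}=(Y_0,\ldots,Y_{n-1})$. Given the entire signal and $Y_{<n}$, the observation $Y_n$ has a strictly positive, jointly measurable density $g_n(X_n,X_{n+1},Y_{<n},\cdot)$ with respect to $\varphi$. The dependence on $X_{n+1}$ is included for use in Section 6.

For $\mu\ll\pi$, put $d\mathbf P^\mu=(d\mu/d\pi)(X_0)\,d\mathbf P$. Under $\mathbf P^\mu$ the process $(X_n,Y_{<n})$ is Markov, with transition probabilities that do not depend on $\mu$. Its law at time $n$ is equivalent to $\mu P^n\otimes\varphi^{\otimes n}$. We write

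$$\mathcal F^Y_+=\mathcal F^Y_{[0,\infty[},\qquad\mathcal G_n=\mathcal F_+^Y\vee\mathcal F^X_{[n,\infty[},\qquad G_{t,m}=\prod_{n=t}^{t+m-1}g_n(X_n,X_{n+1},Y_{<n},Y_n).$$

Let $\bar G_{t,m}$ be the conditional density of $(Y_t,\ldots,Y_{t+m-1})$ given $Y_{<t}$, evaluated at the observed values.

ASSUMPTION 3.1 (Uniform nondegeneracy). For every $m$, the family $\{1/G_{t,m}:t\ge0\}$ is uniformly integrable.

ASSUMPTION 3.2 (Subcritical information). For some $0\le c<\mathsf R$,

$$\liminf_{m\to\infty}\ \sup_{t\ge0}\ \frac1m\,\mathbf E\Big(\log\frac{G_{t,m}}{\bar G_{t,m}}-cm\Big)^+=0.$$

It suffices to check Assumption 3.2 with $\bar G_{t,m}$ replaced by $\psi_m(Y_t,\ldots,Y_{t+m-1})$, where $\psi_m$ is any positive probability density on $F^m$. Indeed, $\mathbf E(\psi_m/\bar G_{t,m})=1$, so $\mathbf E\log^+(\psi_m/\bar G_{t,m})\le1$.

THEOREM 3.3. *Under Assumptions 2.1, 3.1 and 3.2, the identity (1.1) holds and the filter is stable.*

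These assumptions imply $\mathsf R>0$, and hence $(\alpha)$ by Theorem 2.3. The theorem therefore follows from the next three lemmas.

3.2. *Tightness of the conditional density.* Let $\rho_t(Y_{<t},\cdot)$ be the density of $\mathbf P(X_t\in\cdot\,|Y_{<t})$ with respect to $\pi$, and put $L_t=\log\rho_t(Y_{<t},X_t)$.

LEMMA 3.4. *Under Assumptions 2.1 and 3.2,*

$$\lim_{K\to\infty}\liminf_{t\to\infty}\mathbf P(L_t>K)=0.\tag{3.1}$$

PROOF. Fix $c<R<\mathsf R$. The variable $Y_{<t}$ is a probe for $(X_{t+n})_{n\ge0}$, with $\ell_0=L_t$. Let $G'_{t,m}$ be defined like $\bar G_{t,m}$, but conditioning on $(Y_{<t},X_{t+m})$. The Bayes formula gives

$$L_{t+m}=\ell_m+\log\frac{G_{t,m}}{\bar G_{t,m}}+\log\frac{G'_{t,m}}{G_{t,m}},\qquad\mathbf E\frac{G'_{t,m}}{G_{t,m}}=1.\tag{3.2}$$

With $B=\{\ell_m\ge m\vee(\ell_0-Rm)\}$, it follows that

$$L_{t+m}\le\big(m\vee(L_t-Rm)\big)+cm+\Xi_t,$$

where

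$$\Xi_t=Rm\,I_B+(\ell_m-\ell_0)^++\Big(\log\frac{G_{t,m}}{\bar G_{t,m}}-cm\Big)^++\log^+\frac{G'_{t,m}}{G_{t,m}}.$$

The second and fourth terms have mean at most one. Put $\Delta=(R-c)m$. Given $\varepsilon>0$, Theorem 2.3 and Assumption 3.2 allow us to choose $m$ with $\sup_t\mathbf E\,\Xi_t\le\varepsilon\Delta$.

The variables $N_t=(L_t-(1+c)m)^+$ satisfy

$$N_0=0,\qquad N_{t+m}\le(N_t-\Delta)^++\Xi_t.$$

Taking expectations and summing, we get

$$0\le\mathbf EN_{km}\le\Delta\sum_{i<k}\big(\varepsilon-\mathbf P(N_{im}\ge\Delta)\big).$$

Hence $\liminf_t\mathbf P(L_t\ge(1+R)m)\le\varepsilon$. $\square$

3.3. *The exchange.*

LEMMA 3.5. *If $(\alpha)$, Assumption 3.1 and (3.1) hold, then so does (1.1).*

PROOF. Let $A\in\bigcap_n\mathcal G_n$. By the Markov property,

$$M_t:=\mathbf P(A|X_0,\ldots,X_t,Y_{<t})=\phi_t(X_t,Y_{<t})$$

for some $[0,1]$-valued function $\phi_t$. Also $M_t\to I_A$ a.s.

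Fix $m$. Assumption 3.1 gives $\mathbf E(|M_t-M_{t+m}|/G_{t,m})\to0$ as $t\to\infty$. Under the measure $G_{t,m}^{-1}\,d\mathbf P$, the law of $(X,Y_{<t})$ is unchanged, and $(Y_t,\ldots,Y_{t+m-1})$ is independent of it with law $\varphi^{\otimes m}$. Integrating out these variables, we obtain

$$\mathbf E|M_t-M_t'|\xrightarrow{t\to\infty}0,\qquad M_t'=\int\phi_{t+m}(X_{t+m},Y_{<t},y')\,\varphi^{\otimes m}(dy').$$

Condition on $Y_{<t}=y$, and write $\rho=\rho_t(y,\cdot)$ and $\tau(y)=\pi(\rho I_{\rho>e^K})$. Split $\rho$ according to whether $\rho\le e^K$. For measurable $u,v:E\to[0,1]$, this gives

$$|\mathbf E(u(X_t)v(X_{t+m})|y)-\mathbf E(u(X_t)|y)\,\pi(v)|\le e^K\alpha(m)+\tau(y).$$

Applying this also with $u=1$ bounds the conditional covariance of $M_t$ and $M_t'$ by twice the right-hand side. Since $\mathbf E\tau(Y_{<t})=\mathbf P(L_t>K)$,

$$\mathbf E\operatorname{Var}(M_t|Y_{<t})\le\mathbf E|M_t-M_t'|+2e^K\alpha(m)+2\mathbf P(L_t>K).$$

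The left-hand side converges to $\mathbf E\operatorname{Var}(I_A|\mathcal F_+^Y)$. Take the lower limit in $t$, then let $m\to\infty$, and finally let $K\to\infty$. The conditional variance vanishes, so $A$ agrees a.s. with an event in $\mathcal F^Y_+$. $\square$

3.4. *Total variation stability.* The passage from (1.1) to stability follows [25, Section 5.1].

LEMMA 3.6. *If Assumption 2.1 and (1.1) hold, then the filter is stable.*

PROOF. It suffices to compare $\mu\ll\pi$ with $\pi$. Let $f=(d\mu/d\pi)(X_0)$. The Markov property gives $\mathbf E(f|X_n,Y_0,\ldots,Y_n)=\mathbf E(f|\mathcal G_n)$. By the Bayes formula,

$$\|\Pi_n^\mu-\Pi_n^\pi\|_{\rm TV}=\frac{\mathbf E\big(|\mathbf E(f|\mathcal G_n)-\mathbf E(f|\mathcal F^Y_{[0,n]})|\,\big|\,\mathcal F^Y_{[0,n]}\big)}{\mathbf E(f|\mathcal F^Y_{[0,n]})}.$$

With $f\wedge k$ in place of $f$, the numerator tends to zero a.s. by (1.1), martingale convergence and Hunt's lemma [8, Theorem V.45]. The truncation changes the numerator by at most $2\mathbf E((f-k)^+|\mathcal F^Y_{[0,n]})$, which vanishes as $n\to\infty$ and then $k\to\infty$.

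The denominator tends to $\mathbf E(f|\mathcal F^Y_+)$. Let $N\in\mathcal F_+^Y$ be the event that this limit is zero, so that $\mathbf P^\mu(N)=0$. The conditional probability of $N$ given $(X_t,Y_{<t})$ is the same function under $\mathbf P$ and $\mathbf P^\mu$, and it vanishes $\mu P^t\otimes\varphi^{\otimes t}$-a.e. Thus $\mathbf P(N)\le\pi(d\mu P^t/d\pi=0)$, which tends to zero by Assumption 2.1. $\square$

REMARK 3.7. The argument also recovers [25, Theorem 4.2]. Suppose that $(\beta)$ holds and that the law of $G_{t,m}$ does not depend on $t$. Then Assumption 3.1 is automatic. Every probe satisfies $\mathbf P(\ell_m>K)\le\beta(m)+e^{-K}$, and $\mathbf E(1/\bar G_{t,m})=1$. Hence (3.2) gives (3.1) with no constraint on the information, and Lemma 3.5 gives (1.1).

## 4. Observations through a noisy channel.

4.1. *The channel model and main result.* A *channel* consists of a measurable space $\mathsf A$ of inputs and a measurable function $g:\mathsf A\times F\to\,]0,\infty[$ such that each $g(a,\cdot)$ is a probability density with respect to $\varphi$.

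ASSUMPTION 4.1 (Nondegeneracy). We have $\sup_a\int\{g(a,y)^2+g(a,y)^{-1}\}\,\varphi(dy)<\infty$.

This covers finite channels with positive transition probabilities, and additive Gaussian noise with inputs in a bounded subset of $\mathbb R^d$. For a finitely supported law $p$ on $\mathsf A$, put

$$g_p=\sum_ap(a)g(a,\cdot),\qquad\iota(a,y)=\log\frac{g(a,y)}{g_p(y)},\qquad I(p)=\sum_ap(a)\int\iota(a,y)g(a,y)\,\varphi(dy).$$

The Shannon capacity is $\mathsf C=\sup_pI(p)$. It is finite under Assumption 4.1.

A *sensor* is a sequence of measurable maps $h_n:E\times F^n\to\mathsf A$. It defines a model as in Section 3, in which $Y_n$ has the conditional density $g(h_n(X_n,Y_{<n}),\cdot)$.

THEOREM 4.2. *Suppose that Assumptions 2.1 and 4.1 hold.*

1. *If $\mathsf C<\mathsf R$, then for every sensor (1.1) holds and the filter is stable.*
2. *If $\mathsf C>\mathsf R$, then for some sensor (1.1) fails and the filter is not stable.*

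4.2. *Proof of Theorem 4.2: the case $\mathsf C<\mathsf R$.* Assumption 3.1 holds because $\mathbf EG_{t,m}^{-2}\le(\sup_a\int g(a,\cdot)^{-1}d\varphi)^m$.

By Kemperman's theorem [13], a channel of finite capacity admits a probability measure on $F$ with respect to which every output law $g(a,\cdot)\varphi$ has relative entropy at most $\mathsf C$. Let $\psi_0$ be the density of its absolutely continuous part. Choose a probability density $\psi\ge(1-\varepsilon)\psi_0+\varepsilon$, with $\varepsilon>0$ so small that $c=\mathsf C-\log(1-\varepsilon)<\mathsf R$. Put

$$\gamma_n=\log\frac{g(h_n(X_n,Y_{<n}),Y_n)}{\psi(Y_n)}.$$

Given the signal and $Y_{<n}$, this variable has mean at most $c$. Its second moment is bounded uniformly in $n$: for the positive part use Assumption 4.1 and $\psi\ge\varepsilon$, and for the negative part use $\mathbf Ee^{-\gamma_n}=1$. Orthogonality of martingale differences gives

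$$\sup_t\mathbf E(\gamma_t+\cdots+\gamma_{t+m-1}-cm)^+=O(\sqrt m).$$

Thus Assumption 3.2 holds, and Theorem 3.3 applies. $\square$

4.3. *Carrying a bit for a finite time.* From now on $\mathsf C>\mathsf R$. Fix $p$ with $I(p)>\mathsf R$, replace $\mathsf A$ by the support of $p$, and put $d=\#\mathsf A$. We realize each $Y_t$ as a function of the input and a fresh uniform variable, so that different encoders can be run with the same noise.

A *scheme* with parameters $w<n$ and $w'$ uses a finite set $\mathsf J$ of messages. It also uses a random code $(c_t(j))_{t<n,\,j\in\mathsf J}$ with i.i.d. entries of law $p$, and independent uniform variables $\omega_t$. It is run with a bit $s\in\{0,1\}$ as follows.

- At each time $t<n$, the encoder selects a message $J_t$ from a list $\mathsf J_t(X_t)\subset\mathsf J$ and sends $c_t(J_t)$ through the channel.
- The message $J_t$ is a function of $(X_t,Y_{<t},c_{<t},\omega_t)$. It may also depend on $s$, but only when $t<w$.
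- At each time $w\le t\le n+w'$, the decoder outputs a bit $D_t$ as a function of $(X_t,Y_{<t\wedge n},c_{<t\wedge n})$.

LEMMA 4.3. *For every $\varepsilon>0$ there is a $w$, and for every $w'$ there is then an $n>w$, with the following property. For every $\delta>0$ there is a scheme such that $\pi\{x:j\in\mathsf J_t(x)\}\le\delta$ for all $j,t$ and, for either value of $s$,*

$$\mathbf P(D_t=s\text{ for all }w\le t\le n+w')\ge1-\varepsilon.$$

PROOF. Fix $\mathsf R<R<R'<I(p)$. Let $r$ be given by trackability at rate $R$ with error $\varepsilon/6$. Consider a random walk whose steps are distributed as $\iota(a,Y)$, where $a\sim p$ and $Y$ is the corresponding output. Choose $w$ so that this walk stays above $R't$ for all $t\ge w$ with probability at least $1-\varepsilon/6$. Increase $w$, and then choose $n$, so that

$$\sum_{t\ge w}4e^{r-(R'-R)t}\le\varepsilon/6,\qquad4w'e^{r+R(n+w')-R'n}\le\varepsilon/6.\tag{4.1}$$

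Take $\xi$ and $\Lambda_t$ as in Definition 2.2 with horizon $n+w'$, and put $V=\xi(X_0)$. Delete from $\Lambda_t(x)$ the labels with $q_t(x,v)<|\xi|^{1/2}$, and then add the label $\xi(x)$. The deletion costs probability at most $|\xi|^{1/2}\sum_{t\le n+w'}e^{Rt+r}$. If the mesh is small enough, then

$$\#\Lambda_t\le2e^{Rt+r},\qquad\pi\{x:v\in\Lambda_t(x)\}\le2|\xi|^{1/2}\le\delta,$$

and $B=\{V\in\Lambda_t(X_t)\text{ for all }t\le n+w'\}$ has probability at least $1-\varepsilon/3$.

Messages are pairs consisting of a bit and a label, and $\mathsf J_t=\{0,1\}\times\Lambda_t$. For $t\ge w$, let $\hat J_t$ be the message $j\in\mathsf J_t(X_t)$ that satisfies

$$\sum_{u<t\wedge n}\iota(c_u(j),Y_u)\ge R'(t\wedge n),\tag{4.2}$$

if there is exactly one. Otherwise put $\hat J_t=(0,\xi(X_t))$. Let $D_t$ be the first coordinate of $\hat J_t$.

Consider first an ideal encoder that remembers $s$ and $V$. It selects $(s,V)$ if $V\in\Lambda_t(X_t)$, and $(s,\xi(X_t))$ otherwise. Condition on a signal path in $B$. The message $(s,V)$ satisfies (4.2) for all $t\ge w$, except with probability $\varepsilon/6$. The codeword of any other message is independent of the outputs, so the exponential of its sum in (4.2) has mean one. By Markov's inequality and (4.1), some wrong message passes the test with probability at most $\varepsilon/3$. Hence, with probability at least $1-\varepsilon$, the event $B$ occurs and $\hat J_t=(s,V)$ for all $w\le t\le n+w'$.

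We remove the memory of the encoder in two steps. For $w\le t<n$, let it select $\hat J_t$. This changes nothing on the event just described.

For $t<w$, let it use $\omega_t$ to draw $J_t$ from the conditional law of the ideal message given $(X_t,Y_{<t},c_{<t})$. This is a Markovian projection in the sense of [10]. Given that triple and $J_t$, the conditional law of $(X_{t+1},Y_t,c_t)$ is the same for both encoders. By induction, the law of the triple is unchanged at every time $t\le w$. From time $w$ onward, the triple evolves by the same Markov rule in both cases, and this evolution determines the bits $D_t$. The probability of correct decoding is therefore unchanged. $\square$

4.4. *Proof of Theorem 4.2: the case $\mathsf C>\mathsf R$.* For $k\ge1$, put $\varepsilon_k=2^{-k}/100$. Lemma 4.3 provides $w_k$ for the error $\varepsilon_k$, and then $n_k$ for $w'=w_{k+1}$. Set $T_1=0$ and $T_{k+1}=T_k+n_k$. Choose $\delta_k$ so small that

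$$\sum_{T_k\le t<T_{k+1}}(d^{t+1}\delta_k)^{1/2}\le\varepsilon_k.\tag{4.3}$$

Run the $k$th scheme from time $T_k$, with independent codes and variables $\omega_t$. Denote all of the codes and variables $\omega_t$ together by $\mathcal C$.

For $T_k+w_k\le t<T_{k+1}+w_{k+1}$, let $\hat S_t$ be the output of the $k$th decoder. The $k$th encoder needs a bit at the times $T_k\le t<T_k+w_k$. For $k=1$ we give it an independent fair bit $S$, and for $k\ge2$ we give it $\hat S_t$. Once $\mathcal C$ is fixed, both $\hat S_t$ and the channel input are functions of $(X_t,Y_{<t})$ for all $t\ge w_1$.

*The bit survives.* If the first error is made by the $k$th decoder, then the $k$th scheme was run with the constant bit $S$ and failed. This has probability at most $\varepsilon_k$. Hence

$$\mathbf P(\hat S_t\ne S\text{ for some }t\ge w_1)\le0.01.\tag{4.4}$$

*The bit stays hidden.* Let $T_k\le t<T_{k+1}$ and $\kappa_j=\mathbf P(J_t=j|\mathcal C,S,Y_{<t})$. The signal is independent of $(\mathcal C,S)$. Given the signal and $(\mathcal C,S)$, the density of $Y_{<t}$ is at most $\prod_{u<t}\sum_ag(a,y_u)$, a function with integral $d^t$. Also $J_t=j$ requires $j\in\mathsf J_{t-T_k}(X_t)$, which has probability at most $\delta_k$. Consequently,

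$$\mathbf E\max_j\kappa_j\le d^t\delta_k.$$

The conditional law of the input at time $t$ is $\sum_j\kappa_j\delta_{c_t(j)}$, and the weights $\kappa_j$ are independent of $c_t$. Its expected total variation distance from $p$ is thus at most

$$\sum_a\Big(p(a)\,\mathbf E\sum_j\kappa_j^2\Big)^{1/2}\le(d^{t+1}\delta_k)^{1/2}.$$

The same bound holds for the distance between the conditional law of $Y_t$ and $g_p\varphi$. Replacing these conditional laws by $g_p\varphi$ one at a time, and using (4.3), we get

$$\mathbf E\big\|\mathbf P((Y_t)_{t\ge0}\in\cdot\,|\mathcal C,S)-(g_p\varphi)^{\otimes\mathbb Z_+}\big\|_{\rm TV}\le0.01.\tag{4.5}$$

*Conclusion.* Fix a value of $\mathcal C$ for which the conditional versions of (4.4) and (4.5) are both at most $0.02$. No guess of $S$ from $\mathcal F_+^Y$ is then correct with probability above $0.51$. Thus $S'=\hat S_{w_1}$ cannot be guessed from $\mathcal F^Y_+$ with probability above $0.53$. It can be guessed from $(X_t,Y_{<t})$ with probability at least $0.98$. It follows that

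$$\mathbf E\big|\mathbf P(S'=1|X_t,\mathcal F^Y_{[0,t]})-\mathbf P(S'=1|\mathcal F^Y_{[0,t]})\big|\ge0.45\qquad\text{for all }t\ge w_1.\tag{4.6}$$

Condition on $Y_{<w_1}=y$ and restart the clock at $w_1$. We obtain a model with a sensor $h^y$ and an initial law $\nu_y\ll\pi$, in which $S'$ is a function of the initial state. Put $\mu_y=\nu_y(\,\cdot\,|S'=1)$, or $\mu_y=\nu_y$ if the conditioning event is null. By the Bayes formula, the conditional expectation given $\mathcal F^Y_{[0,t]}$ of the integrand in (4.6) equals

$$\mathbf P(S'=1|\mathcal F^Y_{[0,t]})\,\|\Pi^{\mu_y}_{t-w_1}-\Pi^{\nu_y}_{t-w_1}\|_{\rm TV}.$$

If every $h^y$ gave a stable filter, this would tend to zero a.s., contradicting (4.6). So some $h^y$ gives an unstable filter. By Lemma 3.6, (1.1) fails for that sensor. $\square$

## 5. Hidden Markov models.

5.1. *Main results.* We now assume that $Y_n$ has a fixed, strictly positive conditional density $g(X_n,X_{n+1},\cdot)$. No integrability is assumed. The pair $(X_n,Y_n)$ extends to a stationary process indexed by $\mathbb Z$. Its mutual information rate is

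$$\mathsf I=\inf_{k\ge1}\frac1kI(X;Y_{<k})\le I(X;Y_0).$$

THEOREM 5.1. *Suppose that $(\alpha)$ holds, so that $\mathsf R,\mathsf R^*>0$. If $\mathsf I<\mathsf R$, then (1.1) holds and the filter is stable. If $\mathsf I<\mathsf R^*$, then (1.2) holds.*

PROOF. The variables $1/G_{t,m}$ have mean one and a law that does not depend on $t$. This gives Assumption 3.1.

Choose $k$ with $c=I(X;Y_{<k})/k<\mathsf R$, and let $\psi$ be the density of $Y_{<k}$. The variables $\log(G_{ik,k}/\psi(Y_{ik},\ldots,Y_{ik+k-1}))$, $i\ge0$, form an integrable stationary sequence with mean $ck$. This sequence is ergodic, since $(X_n,Y_n)$ is strongly mixing. The $L^1$ ergodic theorem gives Assumption 3.2 along the multiples of $k$, and Theorem 3.3 applies.

For (1.2), apply the same argument to $(X_{1-n},Y_{-n})$. $\square$

The constant is attained. The following example is a stationary relative of the planted polymer on a tree, whose inference transition is studied in [14].

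EXAMPLE 5.2. Take a channel as in Section 4 with finite $\mathsf A$, and a law $p$ on $\mathsf A$ that is not a point mass. Let $\Gamma$ be the free group on two generators, with identity $e$, and put $E=\mathsf A^\Gamma$ and $\pi=p^{\otimes\Gamma}$. Let

$$X_n(\gamma)=X_{n-1}(\zeta_n\gamma),$$

where the $\zeta_n$ are i.i.d. and uniform on the two generators. Let $Y_n$ be the output for the input $a_n=X_n(e)$. The pairs $(a_n,Y_n)$ are i.i.d., so $\mathsf I=I(p)$.

The centered functions in $L^2(\pi)$ have an orthonormal product basis that $\Gamma$ permutes freely. Thus $\varrho_n$ is the norm on $\ell^2(\Gamma)$ of convolution by the uniform law on $2^n$ reduced words of length $n$. Haagerup's inequality [11] bounds the convolution norm of a function supported on words of length $n$ by $n+1$ times its $\ell^2$ norm. Hence $\alpha(n)\le\varrho_n\le(n+1)2^{-n/2}$, and Proposition 2.8 gives

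$$\mathsf R=\mathsf R^*=\log2.$$

So (1.1) and (1.2) hold when $\mathsf I<\log2$.

Suppose that $\mathsf I>\log2$, and put $\mathcal H_k=\mathcal F^Y_{]-\infty,0]}\vee\mathcal F^X_{]-\infty,-k]}$. Given $X_0$, the next $n$ steps of the signal have entropy at most $n\log2$. The chain rule, data processing and stationarity therefore give

$$n(\mathsf I-\log2)\le I(X_0;Y_1,\ldots,Y_n)\le\sum_{k<n}I(\mathcal H_k;a_1).$$

If (1.2) held, then reverse martingale convergence would give $I(\mathcal H_k;a_1)\to I(\mathcal F^Y_{]-\infty,0]};a_1)=0$, a contradiction. The reversed model is isomorphic to the original one, so (1.1) fails as well. In particular, a spectral gap does not justify the exchange at every noise level.

We turn to the necessity of $(\alpha)$ and $(\beta)$. Let $Z_n=(X_n,X_n')$ consist of two independent copies of the chain, and let $(W_n)$ be independent standard Gaussian noise.

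THEOREM 5.3. *The following hold for every stationary Markov chain.*

1. *If $(\alpha)$ holds and $h:E^2\to\mathbb R$ is bounded and measurable, then the model $Y_n=\kappa h(Z_n)+W_n$ satisfies (1.1) for all sufficiently small $\kappa>0$. If $(\alpha)$ fails, there is a bounded continuous $h$ for which (1.1) fails for every $\kappa>0$.*
2. *Condition $(\beta)$ holds if and only if (1.1) holds for every hidden Markov model with signal $Z$ and nondegenerate observations.*

*The same statements are true for (1.2).*

5.2. *Proof of Theorem 5.3.* The last assertion follows by time reversal. Conditions $(\alpha)$ and $(\beta)$ pass from $X$ to $Z$, as the coefficients are at most doubled. The positive statements then follow from Theorem 5.1, using $\mathsf I\le\kappa^2\|h\|_\infty^2/2$, and from Remark 3.7.

For the negative statements we may impose Assumption 2.1, since otherwise (1.1) already fails for observations independent of the signal. Then $X$ is mixing in the sense of ergodic theory, and $Z$ is ergodic. Below, $\mathcal G_n$ refers to the signal $Z$. Both constructions hide the identity of the two copies.

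LEMMA 5.4. *Suppose that the observation density is symmetric in the two copies. Let $s_j$ be random variables that change sign when the copies are swapped, and let $\tau_j\in\{-1,1\}$ be $\mathcal F^Y_+$-measurable. Assume the following.*

1. *Almost surely, $|s_j|=1$ and $s_js_{j+1}=\tau_j$ for all large $j$.*
2. *For each $n$, the sequence $(s_j)$ a.s. eventually agrees with a $\mathcal G_n$-measurable sequence.*

*Then (1.1) fails.*

PROOF. The sequence $\tau_1\cdots\tau_{j-1}s_j$ is a.s. eventually constant, with limit $\Sigma\in\{-1,1\}$. The second condition gives $\Sigma=\mathbf E(\Sigma|\bigcap_n\mathcal G_n)$ a.s. Swapping the copies preserves $\mathbf P$ and the observations, and changes the sign of $\Sigma$. Hence $\mathbf E(\Sigma|\mathcal F^Y_+)=0$. $\square$

LEMMA 5.5. *Suppose that $(\alpha)$ fails. For all $T$ and $\varepsilon>0$, there is a continuous antisymmetric $\sigma:E^2\to[-1,1]$ such that*

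$$\mathbf P(\sigma(Z_0)=\cdots=\sigma(Z_T)\in\{-1,1\})\ge1-\varepsilon.$$

PROOF. Take $\xi$ from Lemma 2.5 with horizon $n$ and with mesh and error at most $n^{-2}$. Let $M_t$ be the set of pairs $(v,i)$, $i\ge1$, such that $v$ occurs at least $i$ times among $\xi(X_{t-n+1}),\ldots,\xi(X_t)$. Then $\#M_t=n$ and $\#(M_0\triangle M_1)\le2$.

Under a uniformly random ordering of the possible pairs, the minima of $M_0$ and $M_1$ differ with probability at most $2/n$. This is the hashing device of [5]. Fix an ordering for which $\mathbf P(\min M_0\ne\min M_1)\le2/n$, and number the pairs by integers.

The variable $\min M_0$ takes each value with probability at most $1/n$. It equals a function $u(X_0)$ except with probability $1/n$. By the theorems of Lusin and Tietze, we may take $u:E\to\mathbb R$ continuous if we allow the exceptional probability $2/n$. Let $\sigma(x,x')$ be $u(x)-u(x')$ truncated to $[-1,1]$. The required event fails with probability at most $(8T+5)/n$. $\square$

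*Suppose that $(\alpha)$ fails.* We choose times $1=T_1<T_2<\cdots$ and functions $\sigma_j$ recursively. The function $\sigma_j$ is given by Lemma 5.5 for $T_j$ and $2^{-j}$. Write

$$h_k=\sum_{i=1}^k8^{-i}\sigma_i\sigma_{i+1},\qquad h=\lim_kh_k,\qquad m_j=\mathbf Eh_{j-2}(Z_0).$$

Given $\sigma_1,\ldots,\sigma_{j-1}$, the ergodic theorem lets us choose $T_j$ with the following property. With probability at least $1-2^{-j}$, the averages over $0\le t<T_j$ of the centered sequences

$$\sigma_{j-1}(Z_t),\qquad h_{j-2}(Z_t)-m_j,\qquad W_t$$

are all at most $16^{-j}$ in absolute value.

The function $h$ is bounded, continuous and symmetric. Put $s_j=\sigma_j(Z_0)$. By the Borel–Cantelli lemma, almost surely for all large $j$ these bounds hold, and $\sigma_j(Z_t)=s_j\in\{-1,1\}$ for $t\le T_j$. For all large $j$ we then have

$$\bigg|\frac1{\kappa T_j}\sum_{t<T_j}Y_t-m_j-8^{-j}s_js_{j+1}\bigg|\le(2+\kappa^{-1})16^{-j}+\frac{8^{-j}}7<8^{-j}.$$

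So $s_js_{j+1}$ is eventually the sign of an observable quantity. For each $n$, we also have $s_j=\sigma_j(Z_n)$ for all large $j$. Lemma 5.4 shows that (1.1) fails for every $\kappa>0$.

*Suppose that $(\beta)$ fails.* Berbee's zero–one law states that a stationary sequence that is mixing in the sense of ergodic theory satisfies either $\beta(n)\to0$ or $\beta(n)=1$ for all $n$; see [3] and [4, Section 4]. Thus the laws of $(X_0,X_n)$ and $(X_0,X'_n)$ are mutually singular for every $n$. By approximation, there are successively finer integer-valued partitions $\xi_j$ and sets $S_{j,n}$ such that, for $1\le n\le4^j$,

$$\mathbf P((\xi_j(X_0),\xi_j(X_n))\notin S_{j,n})\le2^{-j},\qquad\mathbf P((\xi_j(X_0),\xi_j(X_n'))\in S_{j,n})\le2^{-j}.$$

Let $K_t$ be i.i.d. and independent of the signal, with $\mathbf P(K_t=j)=2^{-j}$ for $j\ge1$. The observation $Y_t$ reports $K_t$ and the unordered pair $\{\xi_{K_t}(X_t),\xi_{K_t}(X_t')\}$. With probability $2^{-K_t}$, however, the pair is replaced by a uniformly chosen unordered pair of labels of $\xi_{K_t}$. These observations are symmetric and nondegenerate.

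Let $t_0=0$, and let $t_j$ be the first time after $t_{j-1}$ at which $K_t=j$. These times are observable and independent of the signal. By the Borel–Cantelli lemma, the following hold a.s. for all large $j$.

- The report at time $t_j$ is not replaced, and $t_{j+1}-t_j\le4^j$.
- The $\xi_j$-labels of one copy at time $t_j$ and of one copy at time $t_{j+1}$ form a pair in $S_{j,t_{j+1}-t_j}$ exactly when the two copies are the same.

In particular, the two labels reported at $t_j$ are distinct, and the observations determine how to match them with those reported at $t_{j+1}$. So they determine $s_js_{j+1}$, where $s_j$ is the sign of $\xi_j(X_{t_j})-\xi_j(X'_{t_j})$. As $t_j\ge j$, the variable $s_j$ is $\mathcal G_n$-measurable for $j\ge n$. Lemma 5.4 completes the proof. $\square$

## 6. Continuous time and the theorem of Kunita.

Let $(x_t)_{t\in\mathbb R}$ be a stationary càdlàg Markov process with semigroup $P_t$ and law $\pi$. Let

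$$y_t=\int_0^th(x_s)\,ds+W_t,$$

where $W$ is an independent two-sided Wiener process in $\mathbb R^d$. We assume only that $h\in L^2(\pi;\mathbb R^d)$, and put $v=\pi(|h-\pi(h)|^2)$. The rates $\mathsf R,\mathsf R^*$ are those of the chain $X_n=x_n$. In (1.1) and (1.2), the $\sigma$-fields are now generated by $x$ and by the increments of $y$ over real intervals.

THEOREM 6.1. *Suppose that $(\alpha)$ holds. Then (1.1) holds if $v<2\mathsf R$, and (1.2) holds if $v<2\mathsf R^*$. In particular, both identities hold in each of the following cases.*

1. *$\|P_tf\|_2\le e^{-\lambda t}\|f\|_2$ for all centered $f$ and all $t\ge0$, and $v<4\lambda$.*
2. *$P_1$ is hyperbounded, with no restriction on $v$.*

PROOF. Put $Y_n=(y_{n+s}-y_n)_{0\le s\le1}$. Given the chain $(X_n)$, these paths are independent, and the law of $Y_n$ depends only on $(X_n,X_{n+1})$. This law is a mixture of Cameron–Martin translates of Wiener measure, so it has a strictly positive density. We thus have a model as in Section 5. Comparing with the translate of constant drift $\pi(h)$, and using convexity of relative entropy, gives $I(X;Y_0)\le v/2$. If $v<2\mathsf R$, Theorem 5.1 yields the discrete time identity (1.1).

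Let $A$ belong to the left-hand side of the continuous time identity. By the Markov property, $\mathbf P(A|x_s,y_s:0\le s\le n)$ is a function of $(X_n,Y_{<n})$, and it converges a.s. to $I_A$. Hence $A$ agrees a.s. with an event in the left-hand side of the discrete time identity. This proves (1.1), and (1.2) follows by time reversal. The two special cases follow from Proposition 2.8. $\square$

In Kunita's setting, where $E$ is compact, the signal is Feller and $h$ is continuous, (1.2) implies that the filter has exactly one invariant measure with barycenter $\pi$ [25, Proposition 7.1]. His conclusion is therefore correct for every strongly mixing signal at low signal-to-noise ratio. For a reversible signal that satisfies a logarithmic Sobolev inequality, it is correct at every signal-to-noise ratio, since such a signal has a spectral gap and is hypercontractive [9].

Three questions are not settled here. The first is the critical case $\mathsf C=\mathsf R$. The second is whether the sensor in Theorem 4.2(2) can always be chosen without feedback, as it can in Example 5.2. The third is for which signals a single copy suffices in Theorem 5.3.
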